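\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\numberwithin{equation}{section}

\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\vf}{\varphi}
\newcommand{\oo}{{\omega_1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bC}{\mathbb C}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}

\begin{document}

\baselineskip=15pt


\title{Factor states with no factorial extension}
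\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46L30, 46L05; Secondary 46L10, 20E08, 28A33}
\keywords{Factor state, extension of states, nonseparable $C^*$-algebra, measures on trees, injective subfactor}

\begin{abstract}
Longo and Popa proved that a factor state of a separable $C^*$-algebra $B$ extends to a factor state of every $C^*$-algebra containing $B$.
We show, in ZFC, that this fails without separability, which answers the factor state extension problem in the negative.
The main result gives a group $\Gamma$ of size $\aleph_1$ and a simple nuclear $C^*$-algebra $A\supseteq C^*_r(\Gamma)$
such that the unique trace of $C^*_r(\Gamma)$ has no factorial extension to $A$.
\end{abstract}

\maketitle

\section{Introduction}

A state $\vf$ of a $C^*$-algebra $B$ is a \emph{factor state} if the von Neumann algebra $\pi_\vf(B)''$, generated by its GNS representation, has trivial centre.
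Pure states and extreme traces are the basic examples.
All $C^*$-algebras below are unital, and subalgebras contain the unit.

If $B$ is a subalgebra of $A$ then every pure state of $B$ extends to a pure state of $A$, by the Krein--Milman theorem.
The \emph{factor state extension problem}, which goes back to Sakai \cite{Sa71}, asks whether the same is true of factor states.
The answer is positive when $B$ is nuclear; see Tsui \cite{Ts81}, and Archbold and Batty \cite{AB85} for further sufficient conditions.
In 1984 Longo \cite{Lo84} and Popa \cite{Po84} gave a positive answer for all separable $B$, along with their solution of the factorial Stone--Weierstrass problem for separable algebras.
As far as we know, the general case has remained open since then.

We show here that the answer is negative. The counterexample needs no additional axioms and has the least possible density $\aleph_1$.
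It is an inclusion of simple algebras
\[ C^*_r(\Gamma)\sub C(X)\rtimes_r\Gamma,\]
where $\Gamma$ is a right-angled Artin group and $X$ is the compactification of a tree.

The idea comes from Plebanek's work on spaces of measures \cite{Pl21}. Under $\diamondsuit$, he builds a compact space in $\oo$ steps so that every measure on it is a sum of two parts.
One part lives on a metrizable subspace. The other, past some countable stage, is a product with the Haar measure of the remaining coordinates.
We arrange that a state extending the trace of $C^*_r(\Gamma)$ shows both kinds of behaviour, on two different commutative subalgebras.
On $C(X)$ it is concentrated on a metrizable set, and on an abelian subgroup of $\Gamma$ it eventually splits off a Haar measure.
The generators of $\Gamma$ are chosen so that, over the metrizable set, this Haar measure ends up in the centre.
One new generator serves all the measures of a given stage, which is why $\diamondsuit$ is not needed.

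Section 2 reviews the positive results and ends with the statement of the main theorem.
In section 3 we prepare some facts about measures on trees. The group and the algebras are defined in section 4, and the theorem is proved in section 5.
There we also show that the ${\rm II}_1$ factor $L(\Gamma)$ has no injective subfactor with trivial relative commutant.

\section{Extensions under separability}

The strongest general result on the problem is the following.

\begin{theorem}[Longo \cite{Lo84}, Popa \cite{Po84}]\label{lp}
If $B$ is a separable $C^*$-subalgebra of $A$ then every factor state of $B$ extends to a factor state of $A$.
\end{theorem}

Behind this theorem, and behind the nuclear case, lies an extreme point argument originating with Sakai.
We recall it in a form that shows what a counterexample must look like. No novelty is claimed for this lemma.

\begin{lemma}\label{criterion}
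Let $\vf$ be a state of $B\sub A$, with GNS triple $(\pi,H,\xi)$. Suppose that $\pi(B)'$ has an injective von Neumann subalgebra $N$ such that $N'\cap\pi(B)'=\bC$.
Then $\vf$ extends to a factor state of $A$.
\end{lemma}

\begin{proof}
The algebra $N'$ is injective and contains $\pi(B)$. Hence the unital completely positive maps $A\to N'$ extending $\pi$ form a nonempty convex set, compact in the point-ultraweak topology.
Let $\Phi=V^*\sigma(\cdot)V$ be an extreme point, written in its minimal Stinespring form.
As $\Phi$ is multiplicative on $B$, we have $\sigma(b)V=V\pi(b)$ for $b\in B$.
By \cite[Theorem 1.3.1]{Ar69} there is a $*$-homomorphism $\rho:N\to\sigma(A)'$ such that $\rho(y)V=Vy$ for $y\in N$.

Let $z$ be a central projection of $\sigma(A)''$ and put $\Phi_z=V^*z\sigma(\cdot)V$.
Since $z$ commutes with $\rho(N)$, the map $\Phi_z$ takes values in $N'$. The operator $V^*zV$ commutes with $N$ and with $\pi(B)$, so it is a scalar $t$, and $\Phi_z|B=t\pi$.
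If $0<t<1$ then extremality gives $\Phi_z=t\Phi$, and minimality gives $z=t$, which is impossible. Thus $zV=0$ or $(1-z)V=0$, that is, $z\in\{0,1\}$.
So $\sigma$ is a factor representation, and the vector $V\xi$ defines the required state.
\end{proof}

The lemma applies, with $N=\pi(B)'$, whenever $\pi(B)''$ is an injective factor. This covers all factor states of type I and all factor states of nuclear algebras.
For separable $B$ the difficulty is to find suitable injective subalgebras. In a ${\rm II}_1$ factor with separable predual, a hyperfinite subfactor with trivial relative commutant was constructed by Popa \cite{Po81}.
These results leave the following question.

\begin{problem}\label{problem}
Let $B$ be an arbitrary $C^*$-subalgebra of $A$. Does every factor state of $B$ extend to a factor state of $A$?
\end{problem}

Several other theorems on representations of separable $C^*$-algebras are known to fail in general.
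Weaver \cite{We03} found a prime algebra which is not primitive. Naimark's problem was answered in the negative by Akemann and Weaver \cite{AW04} under $\diamondsuit$, and recently in ZFC by Tanaka \cite{Ta26} and in \cite{OA26}.
Those results concern irreducible representations, which always extend from subalgebras, and we do not use them.

Our answer to Problem \ref{problem} describes the von Neumann algebras of all the extensions. Below, the group $\bT^\oo$ carries its Haar measure.

\begin{theorem}\label{main}
There are simple $C^*$-algebras $B\sub A$ of density $\aleph_1$ such that

\begin{enumerate}[(a)]
\item $A$ is nuclear;
\item $B$ has a unique tracial state $\tau$, and $\pi_\tau(B)''$ is a factor of type ${\rm II}_1$;
\item for every state $\vf$ of $A$ extending $\tau$ there is a von Neumann algebra $N$ with separable predual such that
\[ \pi_\vf(A)''\cong N\vt L^\infty(\bT^\oo)\vt\cB(\ell^2(\oo)).\]
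\end{enumerate}
In particular, the factor state $\tau$ does not extend to a factor state of $A$.
\end{theorem}

By Theorem \ref{lp} the density cannot be lowered. By Lemma \ref{criterion} the algebra $B$ cannot be nuclear, although it is exact.
Factor states of types ${\rm II}_\infty$ and ${\rm III}$ are treated in Corollary \ref{types}.

\section{Measures on compactified trees}

Let $T$ be a simplicial tree, of any cardinality, and let $X$ be the set of all its vertices and ends.
For an oriented edge $e$ we write $Y(e)$ for the set of those $x\in X$ that lie on the same side of $e$ as its terminal vertex.
We call such sets \emph{half-trees}. Reversing $e$ replaces $Y(e)$ by its complement.
We give $X$ the topology generated by the half-trees and call it the \emph{compactification} of $T$. Every automorphism of $T$ acts on $X$ as a homeomorphism.

Fix a vertex $o$ and let $E$ be the set of edges oriented away from $o$. The \emph{level} of an edge is its distance from $o$.
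Identify $x\in X$ with the set $\{e\in E: x\in Y(e)\}$ of the edges on the geodesic from $o$ to $x$.
A subset of $E$ arises in this way if and only if it has at most one edge of each level and contains, with every edge, all the edges between it and $o$.
These conditions are closed, so $X$ is a compact subspace of $2^E$. The vertices are dense in $X$.

The closure $\overline{S}$ of a subtree $S$ consists of the vertices and ends of $S$, and is the compactification of $S$.
Two disjoint subtrees are separated by an edge, so their closures are disjoint.

\begin{notation}\label{not}
Let $S$ be a subtree containing $o$. We write $r_S:X\to\overline{S}$ for the continuous retraction which keeps only those edges of $x\sub E$ that belong to $S$.
\end{notation}

The point $r_S(x)\in\overline{S}$ is determined by the condition that it lies on the same side as $x$ of every edge of $S$.
Hence $r_S$ commutes with all automorphisms of $T$ that preserve $S$.
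By the Stone--Weierstrass theorem, the functions $f\circ r_S$, $f\in C(\overline{S})$, form the $C^*$-algebra generated by $1$ and the indicators of $Y(e)$, where $e$ runs over the edges of $S$.

\begin{lemma}\label{measure}
For every regular Borel probability measure $\mu$ on $X$ there is a countable subtree $S\ni o$ such that $\mu(\overline{S})=1$.
\end{lemma}

\begin{proof}
Let $S$ consist of $o$ and the edges $e\in E$ with $\mu(Y(e))>0$. This is a subtree, since the sets $Y(e)$ decrease along geodesics starting at $o$.
It is countable, since the half-trees of a fixed level are pairwise disjoint.
The complement of $\overline{S}$ is the union of the open null sets $Y(e)$, where $e\in E$ is not in $S$. A compact subset of this union is covered by finitely many of them, so the union is null by regularity.
\end{proof}

Suppose now that a discrete group $\Gamma$ acts on $T$. A \emph{covariant pair} on a Hilbert space $H$ consists of a unital representation $\pi$ of $C(X)$ and a unitary representation $u$ of $\Gamma$ such that
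$u_\gamma\pi(f)u_\gamma^*=\pi(f\circ\gamma^{-1})$. Every unit vector $\xi\in H$ defines a regular measure $\mu_\xi$ on $X$ by $\int f\;{\rm d}\mu_\xi=\la\pi(f)\xi,\xi\ra$.

\begin{lemma}\label{projection}
Let $S$ be a subtree and $\Lambda$ its stabilizer in $\Gamma$. Suppose that $\gamma S\cap S=\emptyset$ for $\gamma\notin\Lambda$.
For every covariant pair $(\pi,u)$ there is a projection $p\in\pi(C(X))''$ such that

\begin{enumerate}[(i)]
\item $p\xi=\xi$ for every unit vector $\xi$ with $\mu_\xi(\overline{S})=1$;
\item $\pi(f)p$ depends only on the restriction of $f$ to $\overline{S}$;
\item $u_\gamma p=pu_\gamma$ for $\gamma\in\Lambda$, and $pu_\gamma p=0$ for $\gamma\notin\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be the regular spectral measure of $\pi$ and put $p=P(\overline{S})$. Then $\la p\xi,\xi\ra=\mu_\xi(\overline{S})$ and $\pi(f)p=\int_{\overline{S}}f\;{\rm d}P$, which gives $(i)$ and $(ii)$.
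By covariance $u_\gamma pu_\gamma^*=P(\gamma\overline{S})$. The set $\gamma\overline{S}$ equals $\overline{S}$ if $\gamma\in\Lambda$, and is disjoint from $\overline{S}$ otherwise.
\end{proof}

We shall also use three published results. They serve only to show that our algebras are simple, that $A$ is nuclear and that $B$ has a unique trace.

\begin{theorem}\label{cited}
\ 

\begin{enumerate}[(a)]
\item {\rm (Paschke and Salinas \cite{PS79})} If a group $\Gamma$ is the free product of two infinite groups then $C^*_r(\Gamma)$ is simple and has a unique tracial state.
\item {\rm (Archbold and Spielberg \cite{AS94})} Let a discrete group $\Gamma$ act on a compact space $X$. If every orbit is dense, and the set of fixed points of every $\gamma\neq1$ has empty interior, then $C(X)\rtimes_r\Gamma$ is simple.
\item {\rm (Brown and Ozawa \cite[5.2.1, 5.2.6 and 4.3.4]{BO08})} Let a countable group $\Gamma$ act on a countable tree with amenable vertex stabilizers.
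Then its action on the compactification $X$ of the tree is amenable, and so $C(X)\rtimes_r\Gamma$ is nuclear.
\end{enumerate}
\end{theorem}

\section{Construction}

We build the group in $\oo$ steps. At step $\alpha$ we first add a generator $g_\alpha$ that commutes with everything constructed so far, and then a free generator $h_\alpha$.
The role of $g_\alpha$ is to produce a centre for the states captured before $\alpha$. The role of $h_\alpha$ is to keep the trace factorial.

\begin{construction}\label{construction}
Let $\Gamma$ be the group with generators $g_\alpha,h_\alpha$, $\alpha<\oo$, and relations
\[ g_\alpha g_\beta=g_\beta g_\alpha,\qquad h_\alpha g_\beta=g_\beta h_\alpha\qquad(\alpha<\beta<\oo).\]
For $\alpha<\oo$ consider the subgroups
\[ \Gamma_\alpha=\la g_\beta,h_\beta:\beta<\alpha\ra,\qquad G^\alpha=\la g_\beta:\beta\ge\alpha\ra,\qquad \Lambda_\alpha=\Gamma_\alpha G^\alpha,\]
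and write $G=G^0$. Note that $G^\alpha$ is abelian and commutes with $\Gamma_\alpha$.

Sending some of the generators to $1$ and fixing the others respects the relations.
It follows that the subgroup generated by any set of generators is presented by the relations among them. Thus $G$ is free abelian, $\Gamma_\alpha\cap G^\alpha=\{1\}$, and
\begin{equation}\label{free}
\Gamma_{\alpha+1}\cong(\Gamma_\alpha\times\bZ)*\bZ.
\end{equation}

The presentation also exhibits $\Gamma$ as a multiple HNN extension of $G$, in which the stable letter $h_\alpha$ centralizes $G^{\alpha+1}$.
Let $T$ be the corresponding Bass--Serre tree \cite[I.5]{Se80}. Its vertex set is $\Gamma/G$, and we write $o$ for the vertex $G$.
For every $\alpha$ and every coset $\gamma G^{\alpha+1}$ there is an edge joining $\gamma o$ to $\gamma h_\alpha o$; we say that this edge has \emph{label} $\alpha$.
The action of $\Gamma$ preserves labels. The stabilizer of $o$ is $G$, and the stabilizer of the edge from $o$ to $h_\alpha o$ is $G^{\alpha+1}$.

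Let $X$ be the compactification of $T$. We put
\[ A=C(X)\rtimes_r\Gamma,\qquad B=C^*_r(\Gamma)\sub A.\]
The canonical unitaries are denoted by $u_\gamma$, and $\tau$ is the canonical trace of $B$, so that $\tau(u_\gamma)=0$ for $\gamma\neq1$.
\end{construction}

Next we describe the countable stages. Delete from $T$ all the edges with labels $\ge\alpha$, and let $T_\alpha$ be the component of $o$ in the remaining forest.
Write $X_\alpha=\overline{T_\alpha}$ and $r_\alpha=r_{T_\alpha}$. Let $A_\alpha$ be the $C^*$-subalgebra of $A$ generated by
\[ \{f\circ r_\alpha: f\in C(X_\alpha)\}\cup\{u_\gamma:\gamma\in\Gamma_\alpha\}.\]

\begin{lemma}\label{stages}
The following hold for every $\alpha<\oo$.

\begin{enumerate}[\bf R(1)]
\item The vertex set of $T_\alpha$ is the countable set $\Gamma_\alpha o$.
\item $\gamma T_\alpha=T_\alpha$ for $\gamma\in\Lambda_\alpha$, and $\gamma T_\alpha\cap T_\alpha=\emptyset$ for $\gamma\notin\Lambda_\alpha$.
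\item $G^\alpha$ is central in $\Lambda_\alpha$ and fixes every point of $X_\alpha$.
\item $\Lambda_\alpha$ has index $\aleph_1$ in $\Gamma$.
\item $A_\alpha$ is separable and isomorphic to $C(X_\alpha)\rtimes_r\Gamma_\alpha$.
\end{enumerate}
Moreover, the algebras $A_\alpha$ form a continuous increasing chain with union $A$, and every regular probability measure on $X$ is concentrated on some $X_\alpha$.
\end{lemma}

\begin{proof}
The edges with label $\beta$ lead from $\gamma o$ to the vertices $\gamma gh_\beta^{\pm1}o$, $g\in G$.
The group generated by $G$ and the $h_\beta$, $\beta<\alpha$, is $\Lambda_\alpha$. So the vertex set of $T_\alpha$ is $\Lambda_\alpha o=\Gamma_\alpha o$, which is R(1).

Since $\Gamma$ preserves labels, it permutes the components of the forest. Thus $\gamma T_\alpha$ equals $T_\alpha$ if $\gamma o\in\Lambda_\alpha o$, and is disjoint from $T_\alpha$ otherwise.
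As $G\sub\Lambda_\alpha$, the first case means that $\gamma\in\Lambda_\alpha$. This gives R(2).

An element of $G^\alpha$ fixes $o$ and commutes with $\Gamma_\alpha$, so it fixes all vertices of $T_\alpha$; hence R(3).
For $\beta\ge\alpha$, the exponent sum of $h_\beta$ is a homomorphism $\Gamma\to\bZ$ vanishing on $\Lambda_\alpha$. Therefore these $h_\beta$ lie in distinct cosets of $\Lambda_\alpha$, and R(4) follows.

The retraction $r_\alpha$ is $\Gamma_\alpha$-equivariant, so $f\mapsto f\circ r_\alpha$ is an equivariant embedding of $C(X_\alpha)$ into $C(X)$.
Reduced crossed products respect equivariant embeddings and passing to subgroups. Together with R(1), this gives R(5).

The algebra $A_\alpha$ is generated by the unitaries $u_\gamma$, $\gamma\in\Gamma_\alpha$, and the indicators of $Y(e)$ for the edges $e$ of $T_\alpha$.
Both $(\Gamma_\alpha)$ and $(T_\alpha)$ are continuous increasing chains, with unions $\Gamma$ and $T$. So the chain $(A_\alpha)$ is continuous and has dense union; the union is closed because $\oo$ has uncountable cofinality.

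Finally, a countable subtree containing $o$ uses only countably many labels, so it lies in some $T_\alpha$. The last assertion now follows from Lemma \ref{measure}.
\end{proof}

\section{Analyzing the resulting crossed product}

We first check parts $(a)$ and $(b)$ of Theorem \ref{main}, together with simplicity.

\begin{lemma}\label{l1}
The algebra $B$ is simple and has density $\aleph_1$. Its only tracial state is $\tau$, and $\pi_\tau(B)''=L(\Gamma)$ is a ${\rm II}_1$ factor.
\end{lemma}

\begin{proof}
The algebra $B$ is the increasing union of the algebras $C^*_r(\Gamma_{\alpha+1})$. By \eqref{free} and Theorem \ref{cited}$(a)$, each of them is simple and has a unique tracial state. Both properties pass to $B$.
A unique tracial state is extreme, hence factorial, and $L(\Gamma)$ is infinite-dimensional. The density of $B$ is $|\Gamma|=\aleph_1$.
\end{proof}

\begin{lemma}\label{l2}
The algebra $A$ is simple and nuclear, and has density $\aleph_1$.
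\end{lemma}

\begin{proof}
The vertex stabilizers of the action of $\Gamma_\alpha$ on $T_\alpha$ are abelian. By R(5) and Theorem \ref{cited}$(c)$ every $A_\alpha$ is nuclear.
So their increasing union $A$ is nuclear, and its density is $\aleph_1$.

To prove simplicity we verify the assumptions of Theorem \ref{cited}$(b)$.
A nonempty open set $U\sub X$ contains a vertex $v$, together with a finite intersection of half-trees $Y(e_1),\ldots,Y(e_n)$ containing $v$.
There are infinitely many branches at $v$, and a branch that includes none of the edges $e_i$ is contained in $U$. So $U$ contains a half-tree.
Since $\Gamma$ is transitive on vertices, it is enough to consider a half-tree $Y=Y(e)$ such that $e$ terminates at $o$.

Let $\beta$ be any ordinal other than the label of $e$. Let $Y^+$ and $Y^-$ be the half-trees determined by the edges from $o$ to $h_\beta o$ and from $o$ to $h_\beta^{-1}o$.
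Both are contained in $Y$, and $h_\beta(X\sm Y^-)=Y^+$. Hence $h_\beta x\in Y$ whenever $x\notin Y$, and so every orbit meets $Y$.

Suppose that $\gamma$ fixes all points of $Y$. Then, for every $\beta$ as above, it fixes $o$ and $h_\beta o$, so $\gamma\in G^{\beta+1}$.
The intersection of these subgroups is trivial, and therefore $\gamma=1$.
\end{proof}

We now turn to the extensions of $\tau$. The next lemma is modelled on \cite[Lemma 3.5]{Pl21}; here Bessel's inequality takes the place of the Radon--Nikodym theorem.

\begin{lemma}\label{l3}
Let $\vf$ be a state of $A$ extending $\tau$. There is $\eta<\oo$ such that the measure $\vf|C(X)$ is concentrated on $X_\eta$ and
\begin{equation}\label{product}
\vf(au_g)=\vf(a)\cdot\tau(u_g)\quad\mbox{whenever } a\in A_\eta,\ g\in G^\eta.
\end{equation}
\end{lemma}

\begin{proof}
Let $(\pi,H,\xi)$ be the GNS triple of $\vf$. Since $\vf$ extends $\tau$, the vectors $\pi(u_\gamma)\xi$, $\gamma\in\Gamma$, are orthonormal. Hence, for every $a\in A$,
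\[ \sum_{\gamma\in\Gamma}|\vf(au_\gamma)|^2=\sum_{\gamma\in\Gamma}|\la\pi(u_\gamma)\xi,\pi(a^*)\xi\ra|^2\le\|a\|^2,\]
and so $\vf(au_\gamma)\neq0$ for only countably many $\gamma$.

By Lemma \ref{stages}, the measure $\vf|C(X)$ is concentrated on some $X_{\alpha_0}$.
Given $\alpha_n$, apply the previous paragraph to a countable dense subset of $A_{\alpha_n}$. We get a countable ordinal $\alpha_{n+1}>\alpha_n$ such that
\[ \vf(au_\gamma)=0\quad\mbox{whenever } a\in A_{\alpha_n},\ \gamma\notin\Gamma_{\alpha_{n+1}}.\]
Put $\eta=\sup_n\alpha_n$. Then $X_{\alpha_0}\sub X_\eta$. The union of the $A_{\alpha_n}$ is dense in $A_\eta$, so $\vf(au_\gamma)=0$ for all $a\in A_\eta$ and $\gamma\notin\Gamma_\eta$.
Since $G^\eta\cap\Gamma_\eta=\{1\}$, this yields \eqref{product}.
\end{proof}

The following theorem gives part $(c)$ and completes the proof of Theorem \ref{main}.

\begin{theorem}\label{structure}
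Let $\vf$ be a state of $A$ extending $\tau$, let $\eta$ be as in Lemma \ref{l3}, and let $\psi=\vf|A_\eta$. Then
\[ \pi_\vf(A)''\cong\pi_\psi(A_\eta)''\vt L^\infty(\bT^\oo)\vt\cB(\ell^2(\oo)).\]
In particular, the centre of $\pi_\vf(A)''$ has no minimal projections, and $\vf$ is not a factor state.
\end{theorem}

\begin{proof}
Let $(\pi,H,\xi)$ be the GNS triple of $\vf$ and put $M=\pi(A)''$. We omit $\pi$ from the notation.
By R(2), Lemma \ref{projection} applies to $S=T_\eta$ and $\Lambda=\Lambda_\eta$. Let $p\in M$ be the resulting projection.
Then $p\xi=\xi$, and $p$ commutes with $C(X)$ and with $u_\gamma$ for $\gamma\in\Lambda_\eta$. In particular, $p$ commutes with $A_\eta$.
\medskip

\noindent {\sc Claim 1.} $M\cong pMp\vt\cB(\ell^2(\oo))$.
\medskip

Let $R$ be a set of representatives of the left cosets of $\Lambda_\eta$. By Lemma \ref{projection}$(iii)$, the projections $u_\gamma pu_\gamma^*$, $\gamma\in R$, are pairwise orthogonal and depend only on the cosets.
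They commute with $C(X)$ and are permuted by $\Gamma$. So their sum commutes with $A$.
It fixes the cyclic vector $\xi$, and therefore equals $1$.
Consequently, the operators $u_\gamma pu_\delta^*$, $\gamma,\delta\in R$, form a system of matrix units in $M$ whose diagonal sums to $1$. Claim 1 follows, since $|R|=\aleph_1$ by R(4).
\medskip

\noindent {\sc Claim 2.} The operators $au_gp$, where $a\in A_\eta$ and $g\in G^\eta$, span a weakly dense subspace of $pMp$. Moreover, every such $u_gp$ commutes with $A_\eta p$.
\medskip

The operators $pfu_\gamma p$, where $f\in C(X)$ and $\gamma\in\Gamma$, span a weakly dense subspace of $pMp$. Such an operator vanishes unless $\gamma\in\Lambda_\eta$.
In that case $\gamma=\delta g$ with $\delta\in\Gamma_\eta$ and $g\in G^\eta$. The functions $f$ and $f\circ r_\eta$ agree on $X_\eta$, so Lemma \ref{projection}$(ii)$ gives
\[ pfu_\gamma p=(f\circ r_\eta)u_\delta\, u_gp,\qquad (f\circ r_\eta)u_\delta\in A_\eta.\]
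This proves the first statement. For the second, R(3) shows that $u_g$ commutes with $u_\delta$ for $\delta\in\Gamma_\eta$, and that $f\circ g^{-1}$ agrees with $f$ on $X_\eta$ for every $f\in C(X)$. Hence
\[ u_gfu_g^*p=(f\circ g^{-1})p=fp,\]
and Claim 2 is proved.
\medskip

The subspace $pH$ is the closure of $pM\xi=pMp\xi$. By Claim 2 it is the closed span of the vectors $au_g\xi$. For $a,b\in A_\eta$ and $g,k\in G^\eta$, Claim 2 and \eqref{product} give
\[ \la au_g\xi,bu_k\xi\ra=\vf(b^*a\,u_{k^{-1}g})=\psi(b^*a)\cdot\tau(u_{k^{-1}g}).\]
Let $(\pi_\psi,H_\psi,\xi_\psi)$ be the GNS triple of $\psi$. It follows that
\[ au_g\xi\mapsto\pi_\psi(a)\xi_\psi\otimes\delta_g\]
defines a unitary from $pH$ onto $H_\psi\otimes\ell^2(G^\eta)$. It carries $ap$ to $\pi_\psi(a)\otimes1$, and $u_gp$ to $1\otimes\lambda_g$, where $\lambda$ is the regular representation of $G^\eta$. Therefore
\[ pMp\cong\pi_\psi(A_\eta)''\vt L(G^\eta).\]
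The group $G^\eta$ is free abelian of rank $\aleph_1$, so $L(G^\eta)\cong L^\infty(\bT^\oo)$. Together with Claim 1 this gives the required isomorphism.
Note that $H_\psi$ is separable, by R(5).
\end{proof}

\begin{remark}
Suppose that the construction is stopped at a countable limit ordinal $\delta$. Then there are ends whose labels are cofinal in $\delta$, and such an end lies in no $X_\alpha$ with $\alpha<\delta$.
So the last assertion of Lemma \ref{stages} fails. This is in accordance with Theorem \ref{lp}.
\end{remark}

Counterexamples of the other types can now be obtained by tensoring. Only type I is excluded, by Lemma \ref{criterion}.

\begin{corollary}\label{types}
For each of the types ${\rm II}_1$, ${\rm II}_\infty$ and ${\rm III}_\lambda$, $0\le\lambda\le1$, there is a factor state of that type, on a simple subalgebra of a simple nuclear $C^*$-algebra of density $\aleph_1$, which has no factorial extension.
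\end{corollary}

\begin{proof}
Let $D$ be the CAR algebra and let $\omega$ be a factor state of $D$. Consider the state $\tau\otimes\omega$ of $B\otimes D\sub A\otimes D$. It generates the factor $L(\Gamma)\vt\pi_\omega(D)''$.
This factor has type ${\rm II}_\infty$ if $\omega$ is pure, and the same type as $\omega$ otherwise, provided that $\omega$ is not of type I. The CAR algebra has factor states of all the listed types.

Suppose that $\vf$ is a factor state of $A\otimes D$ extending $\tau\otimes\omega$. The centre of $\pi_\vf(A\otimes1)''$ commutes with $\pi_\vf(1\otimes D)$, so it is trivial.
Hence $\vf|A$ is a factor state extending $\tau$, contrary to Theorem \ref{structure}.
\end{proof}

Theorem \ref{main} and Lemma \ref{criterion} imply that Popa's theorem \cite{Po81} fails for $L(\Gamma)$, even if nonseparable injective subfactors are allowed.
We finish with a more precise statement. Its proof uses central states, in the manner of Boutonnet and Carderi \cite{BC15}.

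\begin{proposition}\label{injective}
Every injective von Neumann subalgebra $N$ of $L(\Gamma)$ is contained in $L(\Lambda_\alpha)$ for some $\alpha<\oo$.
Consequently, $N'\cap L(\Gamma)$ contains the diffuse algebra $L(G^\alpha)$.
\end{proposition}

\begin{proof}
Let $L(\Gamma)$ act on $\ell^2(\Gamma)$, and let $q$ be the projection onto $L^2(N)$. By injectivity there is a conditional expectation $\Phi:\cB(L^2(N))\to N$.
The formula $\psi(x)=\tau(\Phi(qxq))$ defines a state of $\cB(\ell^2(\Gamma))$. It agrees with $\tau$ on $L(\Gamma)$, and $\psi(v^*xv)=\psi(x)$ for every unitary $v\in N$.
Let $(\sigma,K,\zeta)$ be its GNS triple.

Let $f\in C(X)$ act on $\ell^2(\Gamma)$ by $f\delta_\gamma=f(\gamma o)\delta_\gamma$. Together with the regular representation $\lambda$ of $\Gamma$, this is a covariant pair, and composing with $\sigma$ gives a covariant pair on $K$.
Choose $\alpha$ such that $\mu_\zeta(X_\alpha)=1$, and let $p$ be the projection on $K$ given by Lemma \ref{projection} for $S=T_\alpha$.

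Since $\psi$ extends $\tau$, there is an isometry $W:\ell^2(\Gamma)\to K$ such that $W(x\delta_1)=\sigma(x)\zeta$ for $x\in L(\Gamma)$.
We have $pW\delta_\gamma=p\sigma(\lambda_\gamma)p\zeta$, which is $W\delta_\gamma$ for $\gamma\in\Lambda_\alpha$ and $0$ otherwise.
Thus $pW=WQ$, where $Q$ is the projection onto $\ell^2(\Lambda_\alpha)$.

If $v\in N$ is unitary then the vectors $\sigma(v)\zeta$ and $\zeta$ define the same measure on $X$, so $p\sigma(v)\zeta=\sigma(v)\zeta$.
Hence $Q(v\delta_1)=v\delta_1$, that is, $v\in L(\Lambda_\alpha)$. The second statement follows from R(3).
\end{proof}

\end{document}
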